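\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{\textbf{Embedded non-orientable minimal Lagrangian surfaces in the complex projective plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: \textit{We prove that the closed non-orientable surfaces of genus $5$, $9$ and $17$ admit minimal Lagrangian embeddings in $\CP^2$. This disproves the conjecture that the real projective plane and the Clifford torus are the only closed embedded minimal Lagrangian surfaces in $\CP^2$. Genus $5$ is the least possible for a counterexample.}

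\section{Introduction}

Embeddedness is a strong restriction on a minimal surface. In $S^3$ the Clifford torus is the only embedded minimal torus, by Brendle's theorem \cite{Br}, while embedded examples of every higher genus were found by Lawson \cite{La}.

For Lagrangian surfaces in $\CP^2$ the restriction is stronger still. A closed orientable Lagrangian $L$ is null-homologous. If it is embedded, its self-intersection number is $-\chi(L)$, so $L$ is a torus. It has been conjectured (see the introduction of \cite{LMY}) that, up to congruence, \textit{the only closed embedded minimal Lagrangian surfaces in $\CP^2$ are $\RP^2$ and the Clifford torus}. Luo, Ma and Yin \cite{LMY} recently proved that an embedded minimal Lagrangian torus is the Clifford torus. This settles the orientable case.

Immersed examples of higher genus are known. Haskins and Kapouleas \cite{HK} constructed them by gluing, and Heller, Ouyang and Pedit \cite{HOP} by loop group methods. One family in \cite{HOP} has embedded Legendrian lifts to $S^5$, but by the argument above no immersion of an orientable surface of higher genus is an embedding in $\CP^2$. Here we show that the conjecture fails in the non-orientable case.

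\medskip

\textbf{Setting and main result}. The Hermitian product $\la\cdot,\cdot\ra$ is antilinear in its first entry. We give $\CP^2$ the metric for which the Hopf map $S^5\to\CP^2$ is a Riemannian submersion. The sectional curvatures lie in $[1,4]$, complex lines have area $\pi$, and $\cos \mathrm{dist}([z],[w])=|\la z,w\ra|$ for unit vectors $z,w$. Every isometry is either holomorphic or antiholomorphic, and is induced by a unitary or an antiunitary map respectively. An immersion $f$ of a surface is \textit{Lagrangian} if $f^*\omega=0$, where $\omega$ is the K\"ahler form.

\underline{Example}: The real points form a totally geodesic Lagrangian $\RP^2$, of curvature $1$ and area $2\pi$. The Clifford torus is $\{|z_0|=|z_1|=|z_2|\}$.

Let $N_k$ be the connected sum of $k$ projective planes, so that $\chi(N_k)=2-k$.

\begin{thm}\label{thm:main}
For $k=5,\,9,\,17$ there is a smooth minimal Lagrangian embedding of $N_k$ in $\CP^2$. The three surfaces are invariant under groups of isometries of order $72$, $336$, $720$, and their areas are less than $12.3$, $13.8$, $21.7$ respectively.
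\end{thm}

The value $k=5$ cannot be lowered. By Audin's congruence \cite{Au}, an embedded Lagrangian in $\CP^2$ has $\chi\equiv 0$ or $1$ modulo $4$, which excludes $k=3,4$. The Klein bottle is excluded by Shevchishin's theorem \cite{Sh}. A minimal Lagrangian sphere or projective plane is totally geodesic (see \cite{HOP}).

\medskip

The proof of embeddedness has a parallel in Bellettini \cite{Be} and Bellettini--Rivi\`ere \cite{BR}. A minimal Lagrangian lifts locally to a Legendrian in $S^5$ which is invariant under an almost complex structure $J$ on the contact distribution. Those papers compare such a surface with a \textit{polar family} of $J$-invariant Legendrians attached along a Reeb fibre, which it \textbf{intersects positively}. They use this near a point, to prove regularity. Here the same positivity appears globally, when we count the sheets of the surface that meet one fibre. The area equals $2\pi$ times this number, plus a weighted integral of the intersection with the polar family (Proposition \ref{Prop:polar}).

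Discarding that integral gives a known inequality of Li--Yau type, see \cite{LY} and Montiel--Urbano \cite{MU}. This suffices for $k=5$. For $k=9$ and $k=17$ we bound the integral from below, using the fact that the orbits of the symmetry groups are designs, in the spirit of \cite{DGS}.

It remains to produce minimal Lagrangians of small area. We build them from a triangle by reflections, as in \cite{La} and \cite{KPS}, but we do not impose the Lagrangian condition. We first find an equivariant harmonic map. Its complex points all count with positive sign, and the symmetry leaves no room for them. The K\"ahler angle then solves a perturbation of Laplace's equation, found by Wolfson \cite{Wo}, on a polygon too small to carry a non-zero solution. Symmetry and an area bound were also combined recently, by a different method, to embed non-orientable minimal surfaces in $S^4$ \cite{KKMS}.

\medskip

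Section \ref{groups} describes the three symmetry groups. Theorem \ref{thm:main} is proved in section \ref{proof}. The last section contains some consequences and questions.

\section{Triangles and finite groups}\label{groups}

\subsection{Admissible triangles}

Let $(l,n)$ be $(3,4)$ or $(4,3)$. Let $D\subset\HH^2$ be the closed hyperbolic triangle with vertices $O,A,B$ and angles
$$\frac{\pi}{2l}\ \text{ at } O,\qquad \frac{\pi}{2}\ \text{ at } A,\qquad \frac{\pi}{n}\ \text{ at } B.$$
The reflections $s_{OA},s_{AB},s_{OB}$ in its sides generate a group $\Gamma$ with fundamental domain $D$. Its defining relations say that these are involutions and that
$$(s_{OA}s_{OB})^{2l}=(s_{OA}s_{AB})^2=(s_{OB}s_{AB})^n=1 .$$
We call the images of $D$ \textit{tiles}. The stabilizer $\Gamma_x$ of $x\in D$ is generated by the reflections in the sides through $x$. It has order $4l$, $4$, $2n$ at $O$, $A$, $B$, and order at most $2$ elsewhere.

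Let $\varrho:\Gamma\to\mathrm{Isom}(\CP^2)$ be a homomorphism with finite image $G$, and let $O',A',B'\in\CP^2$. We call these data \textbf{admissible} if the following hold.

\begin{itemize}
\item[(a)] $\varrho$ is injective on $\Gamma_O,\Gamma_A,\Gamma_B$, and the images of these groups fix $O',A',B'$ respectively.
\item[(b)] Either $\varrho(s_{OA})$ is holomorphic and $\varrho(s_{AB}),\varrho(s_{OB})$ are antiholomorphic (\textit{type I}), or $\varrho(s_{OA})$ is antiholomorphic and the other two are holomorphic (\textit{type II}).
\item[(c)] The rotations by $2\pi/l$ about $O$ and by $2\pi/n$ about $B$ are sent to holomorphic isometries. Their differentials at $O'$ and $B'$ have eigenvalues $e^{\pm2\pi i/l}$ and $e^{\pm 2\pi i/n}$ respectively.
\item[(d)] $O',A',B'$ have linearly independent unit representatives with positive real Hermitian products. They therefore span a geodesic triangle $D'$ in a copy of $\RP^2$. The area $E$ of $D'$ is less than $\pi/18$.
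\end{itemize}

By (a), $\ker\varrho$ acts freely on $\HH^2$. Hence $M=\HH^2/\ker\varrho$ is a closed connected surface made of $|G|$ tiles. Counting vertices, edges and faces gives
\begin{equation}\label{eq:euler}
\chi(M)=-\delta\,|G|,\qquad
\delta=\frac14-\frac1{4l}-\frac1{2n}=
\begin{cases}1/24 &\text{if }(l,n)=(3,4),\\ 1/48&\text{if }(l,n)=(4,3).\end{cases}
\end{equation}
We write $H\subset PU(3)$ for the subgroup of holomorphic elements of $G$. It has index two.

\subsection{From a finite group to a triangle}

\begin{Prop}\label{Prop:groups}
There are admissible data with the following properties.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
$k$ & $(l,n)$ & $H$ & $|G|$ & $\chi(M)$ & $|G|\,E$\\ \hline
$5$ & $(3,4)$ & $\Z_3^2\rtimes\Z_4$ & $72$ & $-3$ & $<12.3$\\
$9$ & $(4,3)$ & $PSL(2,7)$ & $336$ & $-7$ & $<13.8$\\
$17$ & $(4,3)$ & $A_6$ & $720$ & $-15$ & $<21.7$
\end{tabular}
\end{center}
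The preimage of $H$ in $SU(3)$ acts irreducibly on $\Sym^2\C^3$ if $k=9$ or $17$, and on $\Sym^3\C^3$ if $k=17$.
\end{Prop}

Put $\eps=e^{2\pi i/3}$, $\lambda=\frac{-1+i\sqrt7}{2}$ and $\varphi=\frac{1+\sqrt5}{2}$. For a unit vector $\nu$, the reflection in $\nu$ is $m_\nu(z)=z-2\la\nu,z\ra\nu$. We use the classical models of two simple subgroups of $PU(3)$, see \cite{LT} and \cite{MBD}.

\begin{itemize}
\item Klein's group $PSL(2,7)$, of order $168$, is generated by the signed permutation matrices and the reflection in $\frac12(\lambda,1,1)$.
\item Valentiner's group $A_6$, of order $360$, is generated by the icosahedral group and the reflection in $\frac1{\sqrt2}(0,1,-\eps)$. Here the icosahedral group is generated by the reflections in the cyclic permutations of $(1,0,0)$ and of $\frac12(\pm\varphi^{-1},\pm1,\pm\varphi)$.
\end{itemize}

We also use an elementary fact. If $|\la\nu,\nu'\ra|=\cos(\pi/j)$ with $j\geq3$, then
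\begin{equation}\label{eq:rot}
m_\nu m_{\nu'}\ \text{ has eigenvalues }\ 1,\ e^{2\pi i/j},\ e^{-2\pi i/j},
\end{equation}
and the first eigenline is $\{\nu,\nu'\}^\perp$.

\begin{proof}[\bf proof of proposition \ref{Prop:groups}]
\textit{Step 1: $k=5$ and $k=9$}. We choose $R\in U(3)$ and unit vectors $\nu,B',O'$. For $k=5$ let $R$ be the Fourier matrix $\frac{1}{\sqrt3}(\eps^{ij})_{i,j=0}^2$, and
$$\nu=\tfrac{1}{\sqrt2}(1,-1,0),\qquad B'=\tfrac1{\sqrt2}(0,1,-1),\qquad O'=\tfrac1{\sqrt3}(1,1,\eps^2).$$
The eigenvalues of $R$ are $1,-1,i$, and $RB'=iB'$. Moreover $\la\nu,R\nu\ra=\frac{\eps-1}{2\sqrt3}$.

For $k=9$ let $R(z_0,z_1,z_2)=(z_2,z_0,z_1)$, and
$$\nu=\tfrac12(\lambda,1,-1),\qquad B'=\tfrac1{\sqrt3}(1,\eps,\eps^2),\qquad O'=\tfrac12(1,\lambda,-1).$$
Again $B'$ is an eigenvector of $R$, and now $\la\nu,R\nu\ra=\lambda/2$.

In both cases $|\la\nu,R\nu\ra|=\cos(\pi/l)$, and $O'$ is orthogonal to $\nu$ and $R\nu$. The differential of $R$ at $B'\in\CP^2$ has eigenvalues $e^{\pm2\pi i/n}$.

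Choose a unitary eigenbasis of $R$ in which $\nu$ has real coordinates, and let $\sigma$ be complex conjugation in that basis. Then $\sigma\nu=\nu$ and $\sigma R\sigma=R^{-1}$, and $\sigma$ fixes the point $B'$. Set
$$\varrho(s_{OA})=m_\nu,\qquad \varrho(s_{AB})=\sigma,\qquad \varrho(s_{OB})=R\sigma .$$
These are involutions, and the first two commute. The third exchanges $\nu$ and $R\nu$. It therefore fixes the point $O'$, and $(m_\nu R\sigma)^2=m_\nu m_{R\nu}$. By (\ref{eq:rot}) this square has order $l$, so the antiholomorphic map $m_\nu R\sigma$ has order $2l$. The three pairwise products thus have orders exactly $2l$, $2$, $n$. Hence $\varrho$ is well defined, injective on the vertex groups, and of type I, and (c) holds. Since $\sigma$ normalizes the group generated by $m_\nu$ and $R$, that group is $H$.

For $k=5$, the maps $m_\nu$ and $R^2$ are two different transpositions of the coordinates. Their product is a cyclic permutation. This and its conjugate by $R$, which is diagonal, generate a normal subgroup $\Z_3^2$ of $H$. So $H=\Z_3^2\rtimes\la R\ra$ has order $36$.

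For $k=9$, $H$ lies in Klein's group. The matrix $-Rm_\nu\in SU(3)$ has trace $\lambda$, so its eigenvalues are $\zeta,\zeta^2,\zeta^4$ with $\zeta=e^{2\pi i/7}$. Thus $42$ divides $|H|$, and $H$ has index at most $4$. By simplicity, $H$ is all of Klein's group.

\medskip

\textit{Step 2: $k=17$}. Take
$$\nu=\tfrac12(\varphi^{-1},1,-\varphi),\qquad \nu_1=(0,1,0),\qquad \nu_2=\tfrac{e^{i\theta}}{\sqrt2}(0,1,-\eps).$$
Since $|1+\varphi\eps|^2=2$, we can choose $\theta$ so that $\la\nu,\nu_2\ra=\frac12=\la\nu,\nu_1\ra$. The three vectors form a basis. The antilinear map $\sigma$ which fixes $\nu$ and exchanges $\nu_1$ and $\nu_2$ conjugates their Gram matrix, so it is an antiunitary involution. Set
$$\varrho(s_{OA})=\sigma,\qquad \varrho(s_{AB})=m_\nu,\qquad \varrho(s_{OB})=m_{\nu_1},$$
$$O'=(1,0,0)\in\{\nu_1,\nu_2\}^\perp,\qquad B'=\tfrac1{\sqrt3}(\varphi,0,\varphi^{-1})\in\{\nu,\nu_1\}^\perp .$$
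We have $(m_{\nu_1}\sigma)^2=m_{\nu_1}m_{\nu_2}$ and $|\la\nu_1,\nu_2\ra|=\cos(\pi/4)$. As before, (\ref{eq:rot}) shows that the pairwise products have orders $8$, $2$, $3$ and that (c) holds. The vertex groups at $O$ and $B$ fix $O'$ and $B'$, and $\varrho$ is of type II.

The group $H$ is generated by $m_\nu,m_{\nu_1},m_{\nu_2}$, so it lies in Valentiner's group. It has elements of order $3$ and $4$. It also has one of order $5$, because $|\la m_\nu\nu_1,\nu_2\ra|=\varphi/2=\cos(\pi/5)$. A proper subgroup of $A_6$ of order divisible by $60$ is isomorphic to $A_5$, which has no element of order $4$. So $H=A_6$.

\medskip

\textit{Step 3: the triangle $D'$}. In each case one of the points $O',B'$ lies on the line $\nu^\perp$. Call it $P_1$, and call the other one $P_2$. Let $A'$ be the normalized orthogonal projection of $P_2$ to $\nu^\perp$. The points $P_2$ and $[\nu]$ are fixed by $\sigma$. Hence $A'$ is fixed by both $\sigma$ and $m_\nu$, and this completes (a).

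Define $h,c\in(0,\frac\pi2)$ by $\sin h=|\la\nu,P_2\ra|$ and $\cos c=|\la O',B'\ra|$. After adjusting phases,
$$P_2=\cos h\,A'+\sin h\,\nu,\qquad \la P_1,A'\ra=\cos h',\qquad \cos h'=\frac{\cos c}{\cos h}.$$
The vectors above give the following values.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c}
$k$ & $\sin^2h$ & $\cos^2c$ & $\tan(h/2)$ & $\tan(h'/2)$\\ \hline
$5$ & $1/4$ & $1/2$ & $<0.2680$ & $<0.3179$\\
$9$ & $(5-\sqrt{21})/12$ & $(5+\sqrt{21})/12$ & $<0.0941$ & $<0.2177$\\
$17$ & $(3-\sqrt5)/8$ & $(3+\sqrt5)/6$ & $<0.1584$ & $<0.0947$
\end{tabular}
\end{center}
In each case $c>h$, so $h'>0$. Thus $D'$ is a spherical right triangle with legs $h$ and $h'$, and
$$\frac E2\leq\tan\frac E2=\tan\frac h2\,\tan\frac{h'}2 .$$
This gives the stated bounds on $|G|E$. In particular $E<0.171<\pi/18$, which is (d). The values of $\chi(M)$ follow from (\ref{eq:euler}).

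\medskip

\textit{Step 4: irreducibility}. On elements of projective order $1,2,3,4,5,7$ in the two simple groups, the character of $\Sym^2\C^3$ has modulus $6,2,0,0,1,1$. On elements of order $1,2,3,4,5$, that of $\Sym^3\C^3$ has modulus $10,2,1,0,0$. Klein's group has $21$ involutions and $48$ elements of order $7$. Valentiner's group has $45$, $80$, $144$ elements of order $2$, $3$, $5$. The three characters have norm one, because
$$36+21\cdot4+48=168,\qquad 36+45\cdot4+144=360,\qquad 100+45\cdot4+80=360 .$$
\end{proof}

\section{Proof of theorem \ref{thm:main}}\label{proof}

Fix admissible data. A map $f:\HH^2\to\CP^2$ is \textit{equivariant} if $f\circ\gamma=\varrho(\gamma)\circ f$ for all $\gamma\in\Gamma$. Such a map descends to $M$. It also descends to the closed Riemann surface $\widetilde M$, the quotient of $\HH^2$ by the orientation-preserving elements of $\ker\varrho$.

Let $N$ be the number of tiles of $\widetilde M$. Then $\chi(\widetilde M)=-\delta N$, and the orbit in $\widetilde M$ of a point $x\in D$ has $N/|\Gamma_x|$ elements. The energy of a map is $\frac12\int|df|^2$, which equals its area if the map is conformal.

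\subsection{An equivariant minimal surface}

We use Struwe's theorem \cite{St} in the following form. The harmonic map heat flow of a smooth map from a closed surface to a closed manifold has a unique maximal smooth solution $u(t)$, $0\leq t<T$. Its energy does not increase, and one of the following holds.
\begin{itemize}
\item[(i)] $T=\infty$, and for some $t_j\to\infty$ the maps $u(t_j)$ converge uniformly and in $W^{1,2}$ to a smooth harmonic map.
\item[(ii)] There are $t_j\to T$, $x_j\to x$ and $r_j\to0$ such that the maps $u(t_j)$, rescaled at $x_j$ on the scale $r_j$, converge in $W^{1,2}_{loc}(\R^2)$ to a non-constant harmonic sphere.
\end{itemize}
We also use that the energy of a harmonic sphere in $\CP^2$ is an integer multiple of $\pi$, see \cite{EW}.

\begin{Prop}\label{Prop:harm}
Let $E<E_1<\pi/18$. There is a smooth, weakly conformal, equivariant harmonic map $f$ with $f(O)=O'$ and $f(B)=B'$, whose area $\mathcal A$ on one tile is less than $E_1$.
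\end{Prop}

\begin{proof}
The sides of $D'$ are the unique minimizing geodesics between their endpoints. By (a), each of them is fixed pointwise by the image of the corresponding reflection. The Riemann mapping theorem gives a homeomorphism $D\to D'$, conformal in the interior, which sends $O,A,B$ to $O',A',B'$. It extends to a continuous equivariant $W^{1,2}$ map on $\widetilde M$, of energy $NE$.

To smooth this map, embed $\CP^2$ in the Hermitian matrices by $[z]\mapsto zz^*$, $|z|=1$. The group $G$ acts there by orthogonal maps. Apply the linear heat semigroup of $\widetilde M$ for a short time and project back to $\CP^2$. The result is smooth and equivariant, and it is close to the original map both uniformly and in $W^{1,2}$. We may assume its energy is less than $NE_1$.

Start the harmonic map flow from this map. By uniqueness, the flow is equivariant. In case (ii), energy at least $\pi$ would concentrate at each point of the orbit of $x$. That orbit has at least $N/16$ points, and the total energy is less than $N\pi/18$. So (i) holds. Let $f$ be the limit.

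By (c), $O'$ and $B'$ are isolated fixed points of $\varrho(\Gamma_O)$ and $\varrho(\Gamma_B)$. The values at $O$ and $B$ therefore stay constant during the smoothing and along the flow.

The Hopf differential of $f$ is holomorphic and invariant under the orientation-preserving subgroup of $\Gamma$. It descends to a quadratic differential on the sphere with at most three poles, all simple. Hence it vanishes, and $f$ is weakly conformal.
\end{proof}

\subsection{The Lagrangian condition}

\textbf{Structure equations}. We recall some formulae for minimal surfaces in $\CP^2$, see \cite{CW}, \cite{EW}, \cite{Wo}. Regard $f^*T\CP^2$ as a Hermitian bundle of rank two with connection $\nabla$. In a holomorphic coordinate $z=x+iy$ write
$$df=a\,dz+b\,d\bar z,\qquad p=|a|^2,\qquad q=|b|^2 .$$
Harmonicity and conformality read
$$\nabla_{\bar z}a=0,\qquad \nabla_zb=0,\qquad \la a,b\ra=0 .$$
The induced metric is $(p+q)|dz|^2$, and $f^*\omega=(p-q)\,dx\wedge dy$. The curvature of the bundle is
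$$[\nabla_{\bar z},\nabla_z]\xi=(q-p)\xi-\la a,\xi\ra a+\la b,\xi\ra b .$$
It follows that $\nabla_{\bar z}\nabla_za=(q-2p)a$ and $\nabla_z\nabla_{\bar z}b=(p-2q)b$. Put $Q=\la b,\nabla_za\ra$. Then $Q\,dz^3$ is a holomorphic cubic differential, and where $pq\neq0$ we have
\begin{equation}\label{eq:toda}
\p_z\p_{\bar z}\log p=q-2p+\frac{|Q|^2}{pq},\qquad
\p_z\p_{\bar z}\log q=p-2q+\frac{|Q|^2}{pq}.
\end{equation}

Reversing the orientation of the surface exchanges $p$ and $q$. So does composing $f$ with an antiholomorphic isometry. Both operations preserve $|Q|$. In particular, a reflection $s\in\Gamma$ with $\varrho(s)$ holomorphic exchanges $p|dz|^2$ and $q|dz|^2$. By (b), one side through $O$ has such a reflection.

Since $f$ is not constant, neither $a$ nor $b$ vanishes identically. They solve Cauchy--Riemann equations, so near any point $z=0$ we can write
$$a=z^{\ord a}\,\tilde a,\qquad b=\bar z^{\,\ord b}\,\tilde b,$$
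with non-negative integer exponents and with $\tilde a,\tilde b$ smooth and non-zero. The function $\kappa=\ord a+\ord b$ is $\Gamma$-invariant. It is positive exactly at the branch points of $f$ and at the points with a complex tangent plane.

\begin{Prop}\label{Prop:nocomplex}
We have $\kappa\equiv0$. In particular $f$ is an immersion.
\end{Prop}

\begin{proof}
\textit{Step 1: parity}. At $O$ we have $\ord a=\ord b$, by the reflection just mentioned. So $\kappa(O)$ is even.

Suppose $n=4$, and choose a coordinate at $B$ in which the rotation by $\pi/2$ is $z\mapsto iz$. Then $f(iz)=g(f(z))$, where $g$ is holomorphic and $dg_{B'}$ has eigenvalues $\pm i$, by (c). Comparing leading terms shows that $i^{1+\ord a}$ and $(-i)^{1+\ord b}$ are eigenvalues of $dg_{B'}$. So $\kappa(B)$ is even in this case.

\medskip

\textit{Step 2: $Q\not\equiv0$}. Suppose $Q\equiv0$. By (\ref{eq:toda}), the singular metric $\sqrt{pq}\,|dz|^2$ has curvature form
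$$-\p_z\p_{\bar z}\log(pq)\,dx\wedge dy=(p+q)\,dx\wedge dy .$$
Its cone angles are $2\pi(1+\kappa/2)$. Gauss--Bonnet on $\widetilde M$, divided by $N$, gives
$$\mathcal A=\pi(Z-2\delta),\qquad Z=\sum_{x\in D}\frac{\kappa(x)}{|\Gamma_x|}.$$
In particular $Z>0$. If $(l,n)=(3,4)$, step 1 gives $Z\geq\min\{\frac2{12},\frac28,\frac14\}=\frac16$, while $2\delta=\frac1{12}$. If $(l,n)=(4,3)$, it gives $Z\geq\min\{\frac2{16},\frac16,\frac14\}=\frac18$, while $2\delta=\frac1{24}$. In both cases $\mathcal A\geq\pi/12$. This contradicts $\mathcal A<\pi/18$.

\medskip

\textit{Step 3: the zeros of $Q$}. A non-zero holomorphic cubic differential on $\widetilde M$ has $-3\chi(\widetilde M)$ zeros. Hence
$$\sum_{x\in D}\frac{\ord_xQ}{|\Gamma_x|}=3\delta .$$
If $(l,n)=(3,4)$, the right-hand side is $\frac18$. The weights $1/|\Gamma_x|$ are $\frac1{12}$ at $O$, $\frac18$ at $B$, and at least $\frac14$ elsewhere. So the only zero of $Q$ in $D$ is a simple zero at $B$.

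If $(l,n)=(4,3)$, the right-hand side is $\frac1{16}$. The weights are $\frac1{16}$ at $O$ and at least $\frac16$ elsewhere. So the only zero in $D$ is a simple zero at $O$.

Since $\la\tilde b,\tilde a\ra=0$, we have $Q=z^{\kappa}\la\tilde b,\nabla_z\tilde a\ra$. Thus $\kappa\leq\ord Q$ everywhere. It follows that $\kappa$ vanishes on $D$ except possibly at the zero of $Q$. There it is at most $1$, and it is even by step 1.
\end{proof}

We now need the Faber--Krahn inequality on surfaces, see \cite{BdC}. Let $\Omega$ be a simply connected relatively compact domain with Gauss curvature at most $K_0>0$ and area less than $4\pi/K_0$. Then its first Dirichlet eigenvalue is at least that of a cap of the same area in the sphere of curvature $K_0$. Comparing with a hemisphere, we get
\begin{equation}\label{eq:FK}
K\leq4\ \text{ and }\ \mathrm{Area}(\Omega)\leq\frac\pi2\quad\Longrightarrow\quad \lambda_1(\Omega)\geq8 .
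\end{equation}

\begin{Prop}\label{Prop:lagr}
The minimal immersion $f$ is Lagrangian.
\end{Prop}

\begin{proof}
By Proposition \ref{Prop:nocomplex}, $v=\frac12\log(p/q)$ is a smooth function on $\HH^2$. The Laplacian of the induced metric is $\Delta=\frac4{p+q}\p_z\p_{\bar z}$. Subtracting the two equations (\ref{eq:toda}) gives
\begin{equation}\label{eq:angle}
\Delta v+6\tanh v=0 .
\end{equation}
Moreover $v\circ\gamma=\pm v$ for every $\gamma\in\Gamma$, and $v$ vanishes on every side whose reflection has holomorphic image.

In type I, let $\Omega$ be the polygon formed by the $2n$ tiles around $B$. Its boundary consists of images of $OA$. In type II, let $\Omega$ be formed by the two tiles sharing the side $OA$. Its boundary consists of images of $AB$ and $OB$. In either case $\Omega$ is a disc, and $v=0$ on $\p\Omega$.

The area of $\Omega$ is at most $8\mathcal A<\pi/2$. Since $f$ is minimal, the Gauss equation gives $K\leq4$. By (\ref{eq:FK}) and (\ref{eq:angle}),
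$$8\int_\Omega v^2\leq\int_\Omega|\nabla v|^2=6\int_\Omega v\tanh v\leq6\int_\Omega v^2 .$$
So $v$ vanishes on $\Omega$, and by symmetry everywhere. Therefore $f^*\omega=0$.
\end{proof}

\subsection{Positive intersections and embeddedness}

\textbf{The polar family}. At $z\in S^5$ the contact hyperplane is the Hermitian complement $z^\perp$. It carries the orthogonal complex structure
$$J\xi=\overline{z\times\xi},$$
where $\times$ is the complex bilinear cross product. This structure satisfies $\omega(\xi,J\xi)=0$, the condition studied in \cite{Be}. Its complex lines are the Legendrian planes on which $\det(z,\cdot,\cdot)$ is real.

Let $f:M\to\CP^2$ be any minimal Lagrangian immersion of a closed surface. Locally $f$ has a minimal Legendrian lift $X$ to $S^5$. After multiplying $X$ by a constant phase, its tangent planes $T$ are $J$-invariant, see \cite[\S2]{HK}.

Fix a unit vector $P$, and put $\beta(z)=|\la P,z\ra|^2$. The gradient of $\beta$ on $S^5$ is horizontal, and $|\grad\beta|^2=4\beta(1-\beta)$. Where $0<\beta<1$, let $V$ be the $J$-invariant plane containing $\grad\beta$. It is tangent to a $J$-invariant great sphere which meets the Hopf fibre over $[P]$. These spheres form the polar family along that fibre.

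Regard $T$ and $V$ as unit $2$-vectors oriented by $J$, and write $T\wedge V=\iota\cdot\mathrm{vol}$ in the contact hyperplane. Two $J$-invariant planes intersect positively, so $\iota\geq0$. More precisely, $\iota$ is the squared length of the component normal to $T$ of any unit vector in $V$. Viewing $\beta$ as a function on $M$, with intrinsic gradient $\nabla\beta$, we get
\begin{equation}\label{eq:I}
I:=4\beta(1-\beta)-|\nabla\beta|^2=4\beta(1-\beta)\,\iota\ \geq\ 0 .
\end{equation}
The function $I$ is smooth on all of $M$, and it vanishes where $\beta$ is $0$ or $1$.

\begin{Prop}\label{Prop:polar}
Let $\mu$ be the number of points in $f^{-1}([P])$, and let $|M|$ be the induced area. Then
\begin{equation}\label{eq:polar}
|M|=2\pi\mu+\frac12\int_M\frac{I}{(1-\beta)^2}.
\end{equation}
In particular $2\pi\mu\leq|M|$. Suppose moreover that $f$ is equivariant under a finite subgroup of $SU(3)$.
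\begin{itemize}
\item[(i)] If the group acts irreducibly on $\Sym^2\C^3$, then $2\pi\mu\leq\frac56|M|$.
\item[(ii)] If it also acts irreducibly on $\Sym^3\C^3$, then $2\pi\mu\leq\frac{29}{54}|M|$.
\end{itemize}
\end{Prop}

\begin{proof}
The function $w=\la P,X\ra$ satisfies $\Delta w=-2w$. The vector $X$ and an orthonormal basis of $T$ form a unitary basis of $\C^3$, so $|w|^2+|\nabla w|^2=1$. Since $\beta=|w|^2$,
\begin{equation}\label{eq:beta}
\Delta\beta=2-6\beta .
\end{equation}
Away from the $\mu$ points where $\beta=1$, it follows that
$$\Delta\log(1-\beta)=\frac{6\beta-2}{1-\beta}-\frac{|\nabla\beta|^2}{(1-\beta)^2}=-2+\frac{I}{(1-\beta)^2}.$$
In normal coordinates $x$ at one of those points, $1-\beta=|x|^2+O(|x|^3)$. So the flux of $\nabla\log(1-\beta)$ out of a small disc tends to $4\pi$. Integrating over the complement of $\mu$ such discs, and letting them shrink, gives (\ref{eq:polar}).

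Now suppose the group acts irreducibly on $\Sym^j\C^3$. The operator
$$\int_M X^{\otimes j}\,(X^{\otimes j})^*$$
on that space does not depend on the choice of local lifts. It has trace $|M|$ and commutes with the group, so it is a scalar by Schur's lemma. Evaluating it on $P^{\otimes j}$ gives
$$\int_M\beta^j=\frac{|M|}{\dim\Sym^j\C^3}.$$
This is $|M|/6$ for $j=2$ and $|M|/10$ for $j=3$. By (\ref{eq:beta}) we always have $\int_M\beta=|M|/3$.

Multiplying (\ref{eq:beta}) by $\beta$ and by $\beta^2$, and integrating by parts,
$$\int_M|\nabla\beta|^2=\int_M(6\beta^2-2\beta),\qquad \int_M\beta|\nabla\beta|^2=\int_M(3\beta^3-\beta^2).$$
In case (i) we obtain
$$\int_MI=\int_M(6\beta-10\beta^2)=\frac{|M|}3 .$$
Since $I\geq0$ and $(1-\beta)^{-2}\geq1$, the last term of (\ref{eq:polar}) is at least $|M|/6$. This proves (i).

In case (ii) we also have
$$\int_M\beta I=\int_M(5\beta^2-7\beta^3)=\frac{2|M|}{15}.$$
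So the mean of $\beta$ with respect to the positive measure $I\,d\mathrm{Area}$ is $\frac25$. By Jensen's inequality,
$$\frac12\int_M\frac I{(1-\beta)^2}\geq\frac12\cdot\frac{|M|}3\cdot\frac{25}9=\frac{25}{54}|M| .$$
This proves (ii).
\end{proof}

\begin{proof}[\bf proof of theorem \ref{thm:main}]
Take the data of Proposition \ref{Prop:groups}, and choose $E_1$ close to $E$. Propositions \ref{Prop:harm}, \ref{Prop:nocomplex} and \ref{Prop:lagr} give a $G$-equivariant minimal Lagrangian immersion $f:M\to\CP^2$. Its area $|G|\mathcal A$ is less than $12.3$, $13.8$, $21.7$ for $k=5,9,17$.

By Proposition \ref{Prop:polar}, at every point of $\CP^2$ the number $2\pi\mu$ is less than
$$12.3,\qquad \tfrac56\cdot13.8=11.5,\qquad \tfrac{29}{54}\cdot21.7<11.7$$
respectively. All three numbers are smaller than $4\pi$, so $\mu\leq1$. Hence $f$ is an injective immersion of a closed surface, and so an embedding.

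Finally, $\chi(M)=2-k$ is odd. Therefore $M$ is non-orientable and diffeomorphic to $N_k$.
\end{proof}

\section{Final remarks}

\textbf{Examples}. Each surface $L$ of theorem \ref{thm:main} gives embedded examples in related settings.

\medskip

$\bullet$ Over each point of $L$ there are exactly six points of $S^5$ at which the horizontal lift of the tangent plane is $J$-invariant. These points form a closed embedded special Legendrian surface. Its Reeb chords all have lengths in $\frac\pi3\Z$.

\medskip

$\bullet$ The full preimage $\widehat L\subset S^5$ of $L$ is an embedded circle bundle over $N_k$. It is Lagrangian in $\C^3$ and minimal in $S^5$. After a dilation, it is a closed embedded Lagrangian self-shrinker in $\C^3$.

\medskip

$\bullet$ The set $\{[\sqrt3\,z:1]:z\in\widehat L\}$ is an embedded minimal Lagrangian in $\CP^3$. Indeed, it has the Legendrian lifts $\frac12(\sqrt3\,e^{it}X,e^{-3it})$, whose phase is constant. This is a case of the product construction in \cite{CLU}. Repeating it gives, in each $\CP^d$ with $d\geq3$, an embedded minimal Lagrangian which is a torus bundle over $N_k$.

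\medskip

\textbf{What remains?} The topological obstructions recalled in the introduction leave the genera $k\equiv1,2$ modulo $4$ with $k\neq2$. We do not know which of these occur for minimal embeddings, and the first undecided value is $k=6$. We also do not know whether infinitely many occur. Our argument uses three exceptional finite subgroups of $PU(3)$, and it does not produce an infinite family.

\end{document}
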